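\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\f}{\mathbb{F}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\aaa}{\mathbb{A}}
\newcommand{\br}{\mathrm{Br}\,}
\newcommand{\brnr}{\mathrm{Br}_{\mathrm{un}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\aut}{\mathrm{Aut}}

\title{Shafarevich's theorem with non-abelian composition factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\Sigma$ be a finite set of non-abelian simple groups, for instance sporadic groups or Chevalley groups over prime fields. We show that a single number field realizes all finite groups whose composition factors are cyclic or in $\Sigma$, provided that each non-abelian factor has an odd prime divisor that does not occur among the Frattini chief factors. For many sets $\Sigma$, this proviso disappears over the cyclotomic $\z_2$-extension of that field. For the groups $\Sp_{2g}(\f_2)$, $E_8(\f_p)$ and the Monster we obtain results over $\q$. These statements follow from Colliot-Th\'el\`ene's conjecture for certain rationally connected varieties lying above $\SL_s/G$, which we prove.

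{\bf MSC classes:} 12F12, 14G12, 14F22, 14M17.
\end{abstract}

\section{Introduction}
Let $k$ be a number field and $G$ a finite subgroup of $\SL_s(k)$. A rational point of the homogeneous space $\SL_s/G$ determines a homomorphism from the absolute Galois group of $k$ to $G$. Colliot-Th\'el\`ene's conjecture predicts that the unramified Brauer group accounts for every failure of weak approximation on this space. Lucchini Arteche computed that group in \cite{LA} and showed that it imposes no condition at the good places. The conjecture would therefore produce Galois extensions of $k$ with group $G$ and prescribed completions, and in particular solve the inverse Galois problem.

For solvable $G$ this program is complete. Harpaz and Wittenberg treated supersolvable groups \cite{HW20,HW24}, and Demeio recently treated all solvable groups \cite{Dem}, thereby refining Shafarevich's theorem. For non-solvable groups, the conjecture is known when Noether's problem has a positive answer, as it does for alternating groups \cite{STZ}, and for some further families, mostly split extensions \cite{Har07,BN}.

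Even the existence part of Shafarevich's theorem has resisted the addition of a non-abelian simple group $S$ to the list of composition factors. Matzat's GAR-realizations solve embedding problems with kernel $S^n$, and Shafarevich's method solves split problems with nilpotent kernel, cf.~\cite[Ch.~IV]{MM}. What is left are Frattini embedding problems over non-solvable groups. They are always solvable over the maximal cyclotomic extension of $k$, but over $k$ itself they have local and global obstructions. Enlarging $k$ does not obviously help. Each finite group is a Galois group over some number field, but the field provided by Riemann's existence theorem depends on the group, and Fried's conjectures on modular towers \cite{Fr} predict that no fixed field will do for covers with a bounded number of branch points.\\

In this paper we solve these Frattini problems over a fixed field, for a large class of groups. Let $\Sigma$ be a finite set of non-abelian simple groups. For the purposes of this introduction, suppose that each of them is alternating of degree $\neq 6$, sporadic, or an untwisted group of Lie type over a prime field. We construct a number field $k_\Sigma$ and prove the following.
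\begin{itemize}\setlength{\itemsep}{0em}
\item Let $G$ be a finite group whose non-abelian composition factors lie in $\Sigma$. Suppose that each of these factors has an odd prime divisor that divides the order of no Frattini chief factor of $G$. Then $G$ is a Galois group over every number field containing $k_\Sigma$, and one can prescribe Frobenius elements (Theorem \ref{thm fixed}).
\item If the members of $\Sigma$ have cyclic outer automorphism groups, then \emph{every} finite group whose non-abelian composition factors lie in $\Sigma$ is a Galois group over $k_\Sigma(\mu_{2^\infty})$ (Theorem \ref{thm tower}).
\item For certain infinite sets $\Sigma$, no extension of $\q$ is needed. For example, every finite group whose composition factors are cyclic of odd order or of the form $\Sp_{2g}(\f_2)$, $g\geq 3$, is a Galois group over $\q$ (Theorem \ref{thm Q}).
\end{itemize}
There is no bound on the number of solvable and non-solvable layers of $G$, and the extensions need not split. These results fall short of Colliot-Th\'el\`ene's conjecture for $\SL_s/G$. The remark that closes the paper explains where the method stops.

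We replace $\SL_s/G$ by a quotient $X=(\SL_s\times\prod Y_i^{n_i})/G$, with one factor for each non-abelian chief factor $S_i^{n_i}$ of $G$, where $Y_i$ is an $S_i$-cover of a projective space. The $Y_i$ depend only on the simple groups and their automorphisms, which is why a single field suffices. They are usually curves of large genus, but $X$ is rationally connected, and we prove the conjecture for $X$ by going through a chief series (Theorem \ref{thm main}). Abelian factors are handled by Demeio's theorem and non-abelian ones by Harari's fibration theorem \cite{Har97}. The latter requires split fibres, and the main point is to obtain them by choosing the orders of the inertia groups of the $Y_i$. The principle that inertia of order prime to the kernel is harmless is not new: it underlies Mestre's realization of the double cover of $A_n$ \cite{Mes}, and it also appears in \cite{Fr}.\\

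Section \ref{sec prelim} contains notation and the two theorems just mentioned. Section \ref{sec varieties} constructs the varieties. Section \ref{sec abelian} treats an abelian chief factor, and section \ref{sec main} proves the main theorem. The applications are in section \ref{sec app}.

\section{Notations and preliminaries}\label{sec prelim}
All fields have characteristic 0, and $k$ is a number field with set of places $\Omega$. For a field $K$, we write $\Gamma_K$ for its absolute Galois group. Homomorphisms defined on $\Gamma_K$ are continuous. Varieties are quasi-projective, and finite groups act on them on the right. A smooth variety is called rationally connected if it is geometrically integral and has a rationally connected smooth compactification. For a set of primes $\pi$, a \emph{$\pi$-group} is a finite group whose order has all its prime factors in $\pi$.

\subsection{Twists}\label{sec twists}
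Let a finite group $G$ act on a $k$-variety $Z$. Let $K\supset k$ be a field and $\varphi:\Gamma_K\to G$ a homomorphism. The twist $Z_\varphi$ is the $K$-form of $Z$ with
\[Z_\varphi(K)=\{z\in Z(\bar K)\mid \gamma(z)=z\,\varphi(\gamma)\text{ for all }\gamma\in\Gamma_K\},\]
and similarly over extensions of $K$.

Suppose that $M$ is normal in $G$ and acts freely on $Z$. Put $X=Z/M$ and let $\psi:\Gamma_K\to G/M$. A point $x\in X_\psi(K)$ and a point $z\in Z(\bar K)$ above it determine a unique lift $\varphi:\Gamma_K\to G$ of $\psi$ such that $z\in Z_\varphi(K)$. Changing $z$ conjugates $\varphi$ by an element of $M$. We call $\varphi$ the \emph{lift defined by $x$}. If $K$ is a local field, its $M$-conjugacy class is a locally constant function of $x$.

\subsection{The Brauer-Manin obstruction}
For a smooth rationally connected $k$-variety $X$, put $X(k_\Omega)=\prod_{v\in\Omega}X(k_v)$. We say that $X$ \emph{satisfies} (BM) if $X(k)$ is dense in the subset $X(k_\Omega)^{\brnr}$ of points orthogonal to the unramified Brauer group $\brnr X$. This group is finite modulo constants, and (BM) is a birational invariant of smooth rationally connected varieties. Colliot-Th\'el\`ene's conjecture asserts that it always holds.

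A scheme of finite type over a field is \emph{split} if it has a non-empty geometrically integral open subscheme. The following theorem is \cite[Thm.~3.2.1]{Har97} combined with \cite{GHS}; see also \cite[\S9]{HW16}.

\begin{thm}[Harari]\label{thm harari}
Let $X$ be a smooth projective integral $k$-variety and $f:X\to\pp^e_k$ a dominant morphism with rationally connected generic fibre. Assume that the fibres above the points of codimension 1 are split, and that the fibres above the $k$-points of a dense open subset satisfy {\rm(BM)}. Then $X$ satisfies {\rm(BM)}.
\end{thm}

The second input is \cite[Thm.~1.4]{Dem}.

\begin{thm}[Demeio]\label{thm demeio}
Let $T\to Q$ be a surjective homomorphism of $k$-tori, with $Q$ quasi-trivial. Let $V$ be a variety with an action of $T$, and $V\to Q$ a smooth $T$-equivariant morphism with rationally connected fibres. Fix a point of $V(k_\Omega)^{\brnr}$ and finitely many finite places. Then there exist $q\in Q(k)$ and a point of $V_q(k_\Omega)^{\brnr}$ that is arbitrarily close to the given point at these places, and lies in the same connected component of $V(k_v)$ at each archimedean place $v$.
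\end{thm}

\subsection{Chief factors}
Let $M=N_1/N_2$ be a chief factor of a finite group $G$. If $M$ is abelian, then either it has a complement in $G/N_2$, or it lies in the Frattini subgroup of $G/N_2$. In the second case it is called a \emph{Frattini} chief factor. Denote by $G^{(\infty)}$ the last term of the derived series of $G$.

\begin{defi}
A prime $\ell$ is a \emph{Frattini prime} of $G$ if it divides the order of a Frattini chief factor $N_1/N_2$ of $G$ with $N_1\subset G^{(\infty)}$.
\end{defi}

If $M$ is non-abelian, it is a product of $n$ simple groups permuted transitively by $G$. Let $S$ be one of them and $H\subset G$ its normalizer, which has index $n$. The image $A$ of $H$ in $\aut(S)$ contains $S$. We call it the \emph{automizer} of $M$.

\begin{defi}
A group $A$ with $S\subset A\subset\aut(S)$ is \emph{polyhedral} if $A=S\rtimes O$, where $O$ is isomorphic to a finite subgroup of $\mathrm{PGL}_2(\C)$. It is \emph{of cyclic type} if moreover $O$ is cyclic, possibly trivial.
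\end{defi}

Both properties pass from $\aut(S)$ to its subgroups containing $S$. By the standard description of outer automorphism groups and the splitting criterion of \cite{LMM}, $\aut(S)$ is polyhedral when $S$ is alternating of degree $\neq6$, sporadic, or a simple untwisted group of Lie type over a prime field. In these cases it is of cyclic type, except for some groups of Lie type $A_n$ ($n\geq2$), $D_n$ and $E_6$. It is also of cyclic type for the simple groups $\mathrm{PSL}_2(\f_{2^f})$, $G_2(\f_q)$, $F_4(\f_q)$ and $E_8(\f_q)$. This list serves only to give examples.

\section{The varieties attached to a chief series}\label{sec varieties}
\begin{defi}\label{def model}
Let $S$ be a non-abelian simple group, $S\subset A\subset\aut(S)$, and $\pi$ a set of primes. A \emph{$\pi$-model} of $A$ over $k$ consists of a smooth projective geometrically integral $k$-variety $Y$ with a faithful action of $A$, an action of $A/S$ on some $\pp^d_k$, and an $A$-equivariant dominant morphism $Y\to\pp^d_k$, such that:
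\begin{itemize}\setlength{\itemsep}{0em}
\item[(M1)] $k(Y)^S=k(\pp^d)$;
\item[(M2)] the inertia groups of $k(Y)/k(\pp^d)$ at the prime divisors of $\pp^d$ are $\pi$-groups;
\item[(M3)] either the action of $A/S$ on $\pp^d$ comes from a linear action on $k^{d+1}$, or no prime of $\pi$ divides $d+1$.
\end{itemize}
\end{defi}

Let $M=N_1/N_2$ be a non-abelian chief factor of $G$, with $S,n,H,A$ as above. For a variety $Y$ with an action of $A$, and hence of $H$, put
\[Y^{[M]}=\{f:G\to Y\mid f(xh)=f(x)h\text{ for all }x\in G,\ h\in H\}.\]
The group $G$ acts on it by $(fg)(x)=f(gx)$. Evaluation at representatives of $G/H$ identifies $Y^{[M]}$ with $Y^n$. For $g\in N_1$ we have $(fg)(x)=f(x)\cdot x^{-1}gx$. Thus $N_2$ acts trivially, and $M\cong S^n$ acts factor by factor. In particular, if $Y\to\pp^d$ is a model, then $N_1$ acts trivially on $(\pp^d)^{[M]}$, and $Y^{[M]}\to(\pp^d)^{[M]}$ is an $M$-torsor above a dense $G$-stable open subset.

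Let $\psi:\Gamma_K\to G/N_1$. Choose representatives $xH$ of the $\Gamma_K$-orbits in $G/H$, and let $K_x$ be the fixed field of the stabilizer of $xH$. The map $\gamma\mapsto x^{-1}\psi(\gamma)x$ induces a homomorphism $\psi_x:\Gamma_{K_x}\to A/S$. Evaluation at the elements $x$ gives an isomorphism
\begin{equation}\label{eq weil}
\big((\pp^d)^{[M]}\big)_\psi\;\cong\;\prod_x R_{K_x/K}\big(\pp^d_{\psi_x}\big).
\end{equation}
The right-hand side is a product of Weil restrictions of Severi-Brauer varieties.\\

Until the end of section \ref{sec main}, we fix a set of primes $\pi$, a finite group $G\subset\SL_s(k)$, a normal subgroup $N$ of $G$, and a series
\[N=G_0\supset G_1\supset\dots\supset G_m=1\]
of normal subgroups of $G$ whose quotients $M_i=G_i/G_{i+1}$ are chief factors of $G$. We make two assumptions.
\begin{itemize}\setlength{\itemsep}{0em}
\item[(H1)] For each non-abelian $M_i$, we are given a $\pi$-model $Y_i\to\pp^{d_i}$ of its automizer.
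\item[(H2)] If $M_j$ is an abelian $\pi$-group and $M_i$ is non-abelian for some $i<j$, then $M_j$ has a complement in $G/G_{j+1}$.
\end{itemize}
For $0\leq i\leq m$, define
\[Z_i=\SL_s\times\prod_{\substack{j\geq i\\ M_j\text{ non-abelian}}}Y_j^{[M_j]},\qquad X_i=Z_i/G_i.\]
Here $G$ acts diagonally, by right multiplication on $\SL_s$. The action is free, so $X_i$ is a smooth geometrically integral variety with an action of $G/G_i$. We write $X_{i,\psi}$ for its twist by $\psi:\Gamma_K\to G/G_i$. When $M_i$ is non-abelian, we put $B_i=(\pp^{d_i})^{[M_i]}$ and fix a dense $G$-stable open subset $U_i\subset B_i$ above which $Y_i^{[M_i]}$ is an $M_i$-torsor.

\begin{pro}\label{prop structure}
Let $K\supset k$ be a field and $\psi:\Gamma_K\to G/G_i$.
\begin{enumerate}\setlength{\itemsep}{0em}
\item If $i=m$, then $X_{i,\psi}\cong\SL_{s,K}$.
\item If $M_i$ is abelian and $\psi':\Gamma_K\to G/G_{i+1}$ lifts $\psi$, then $X_{i+1,\psi'}\to X_{i,\psi}$ is a torsor under the finite $K$-group $M_{i,\psi}$ obtained by letting $\Gamma_K$ act on $M_i$ through $\psi$. Its twists are the torsors given by the other lifts of $\psi$.
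\item If $M_i$ is non-abelian, there is a morphism $X_{i,\psi}\to B_{i,\psi}$. Its fibre above a point $b\in U_{i,\psi}(K')$, for any field $K'\supset K$, is isomorphic to $X_{i+1,\psi_b}$, where $\psi_b:\Gamma_{K'}\to G/G_{i+1}$ is the lift defined by $b$.
\item The variety $X_{i,\psi}$ is rationally connected.
\end{enumerate}
\end{pro}

\begin{proof}
In (1), the twist is a left torsor under $\SL_s$, hence trivial. In (2) we have $Z_i=Z_{i+1}$, so $X_{i+1}\to X_i$ is an $M_i$-torsor, and two lifts of $\psi$ differ by a cocycle with values in $M_{i,\psi}$.

In (3), the projection $Z_i=Y_i^{[M_i]}\times Z_{i+1}\to B_i$ is $G$-equivariant and $G_i$-invariant, which gives the morphism. Let $y\in Y_i^{[M_i]}(\bar K')$ lie above $b$, so that $\gamma(y)=y\psi_b(\gamma)$. The geometric fibre is $(yM_i\times Z_{i+1})/G_i$, and $z\mapsto(y,z)$ identifies it with $Z_{i+1}/G_{i+1}$. By the formula for $\gamma(y)$, this identification descends to the twist by $\psi_b$.

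Assertion (4) can be checked over $\bar K$. It follows by descending induction from (1), (2), (3) and \cite[Cor.~1.3]{GHS}.
\end{proof}

\section{The case of an abelian chief factor}\label{sec abelian}
The next proposition is an instance of the solvable descent of \cite[\S3.1]{Dem}, which follows the method of \cite{HW20,HW24}. We recall how it is deduced from Theorem \ref{thm demeio}, since the torsor is not given in advance in our situation.

\begin{pro}\label{prop abelian}
Assume that $M_i$ is abelian and let $\psi:\Gamma_k\to G/G_i$. If $X_{i+1,\psi'}$ satisfies {\rm(BM)} for every lift $\psi'$ of $\psi$, then so does $X_{i,\psi}$.
\end{pro}

\begin{proof}
Write $X=X_{i,\psi}$ and $M=M_{i,\psi}$. We may assume that $X(k_\Omega)^{\brnr}\neq\emptyset$. By \cite[Prop.~1.3]{CTS}, there is an exact sequence
\[1\to M\to T\to Q\to 1,\]
where $T$ is a torus and $Q$ is a quasi-trivial torus.

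We first show that $\psi$ has a lift. A smooth compactification of $X$ has a non-empty Brauer-Manin set and a free geometric Picard group of finite rank. Hence the inclusion $\bar k^*\subset\bar k(X)^*$ has a $\Gamma_k$-equivariant retraction \cite[Prop.~6.1.4 and Thm.~2.3.4]{Sko}. Consider the maps
\[H^2(k,M)\to H^2(k,T)\to H^2(\Gamma_k,T(\bar k(X)))\to H^2(k(X),T).\]
The middle one is injective thanks to the retraction, and the other two are injective by Hilbert's Theorem 90. So $H^2(k,M)\to H^2(k(X),M)$ is injective. The obstruction to lifting $\psi$ lies in its kernel, because the generic point of $X$ defines a lift over $k(X)$. Therefore $\psi$ has a lift $\psi'$.

Put $W=X_{i+1,\psi'}$. The $T$-torsor $W\times^MT\to X$ has a rationally connected total space. By descent under tori \cite[Cor.~2.2]{HW20}, any point of $X(k_\Omega)^{\brnr}$ can be approximated by the image of a point $(y_v)\in V(k_\Omega)^{\brnr}$, where $V$ is a twist of this torsor. Since $H^1(k,Q)=0$, there is a smooth $T$-equivariant morphism $V\to Q$. Its fibres above $k$-points are $M$-torsors over $X$ that become isomorphic to $W$ over $\bar k$. They are thus twists of $W$, and satisfy (BM) by hypothesis.

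Theorem \ref{thm demeio} yields $q\in Q(k)$ and $(y'_v)\in V_q(k_\Omega)^{\brnr}$, close to $(y_v)$ at the finite places under consideration. At an archimedean place $v$, join $y_v$ to $y'_v$ by a path in $V(k_v)$. The map $T(k_v)\to Q(k_v)$ is a covering on identity components. So we may translate this path by a path in $T(k_v)$ ending at $1$ and make it lie in $V_q(k_v)$. Its new starting point has the same image in $X$ as $y_v$. It may replace $y'_v$, because the evaluation of Brauer classes is locally constant. It now suffices to approximate $(y'_v)$ by a point of $V_q(k)$ and to project to $X$.
\end{proof}

\section{The Brauer-Manin obstruction for the varieties $X_{i,\psi}$}\label{sec main}
\begin{thm}\label{thm main}
Under assumptions {\rm(H1)} and {\rm(H2)}, the variety $X_{i,\psi}$ satisfies {\rm(BM)} for every $i$ and every $\psi:\Gamma_k\to G/G_i$.
\end{thm}

Two lemmas will provide the split fibres required by Theorem \ref{thm harari}.

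\begin{lem}\label{lem cd}
Assume that $M_i$ is non-abelian. Let $F\supset k$ be a field such that $\mathrm{cd}_\ell(F)\leq1$ for every prime $\ell\notin\pi$. Then $X_{j,\psi}(F)\neq\emptyset$ for every $j>i$ and every $\psi:\Gamma_F\to G/G_j$.
\end{lem}

\begin{proof}
We use descending induction on $j$ and Proposition \ref{prop structure}. The case $j=m$ is clear.

Suppose that $M_j$ is an abelian $\ell$-group. If $\ell\notin\pi$, then $H^2(F,M_{j,\psi})=0$. If $\ell\in\pi$, then $G/G_{j+1}\to G/G_j$ has a section by (H2). In both cases $\psi$ has a lift $\psi'$, and an $F$-point of $X_{j+1,\psi'}$ maps to an $F$-point of $X_{j,\psi}$.

Suppose that $M_j$ is non-abelian. The Severi-Brauer varieties in \eqref{eq weil} are then trivial. In the first case of (M3), this is Hilbert's Theorem 90. In the second, their classes are killed by $d_j+1$, while the Brauer group of a finite extension of $F$ has no $\ell$-torsion for $\ell\notin\pi$. Hence $B_{j,\psi}$ is $F$-rational, and there is a point $b\in U_{j,\psi}(F)$. The fibre $X_{j+1,\psi_b}$ has an $F$-point by induction.
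\end{proof}

\begin{lem}\label{lem laurent}
Assume that $M_i$ is non-abelian. Let $E\supset k$ be a field of cohomological dimension $\leq1$. Let $\psi:\Gamma_{E((t))}\to G/G_{i+1}$ map the inertia subgroup onto a $\pi$-group. Then $X_{i+1,\psi}$ has an $E((t))$-point.
\end{lem}

\begin{proof}
Fix a compatible system of roots of $t$. Let $F$ be the union of the fields $E((t^{1/a}))$, where $a$ runs through the positive integers with no prime factor in $\pi$. Then
\[\Gamma_F\cong\Big(\prod_{\ell\in\pi}\z_\ell(1)\Big)\rtimes\Gamma_E,\]
so $\mathrm{cd}_\ell(F)\leq1$ for $\ell\notin\pi$. By Lemma \ref{lem cd}, the variety $X_{i+1,\psi}$ has an $F$-point. It therefore has a point over $E((u))$, where $u=t^{1/a}$ for some such $a$.

Let $e$ be the order of the image of inertia. It is prime to $a$, so after replacing $a$ by a power we may assume that $a\equiv1\pmod e$. The homomorphism $\psi$ factors through the Galois group $\mu_e\rtimes\Gamma_E$ of the extension of $E((t))$ generated by $\bar E$ and $t^{1/e}$. The extension of $E((u))$ generated by $\bar E$ and $u^{1/e}$ has the same Galois group. Since $t^{1/e}=(u^{1/e})^a$, the restriction map between these groups is $(\zeta,\gamma)\mapsto(\zeta^a,\gamma)$, which is the identity.

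Thus the $E$-isomorphism $E((u))\to E((t))$ sending $u$ to $t$ carries the restriction of $\psi$ to $\psi$ itself. As $X_{i+1}$ and its group action are defined over $k$, it carries our point to an $E((t))$-point of $X_{i+1,\psi}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
We argue by descending induction on $i$. For $i=m$ the variety is $\SL_s$, which has weak approximation. If $M_i$ is abelian, we apply Proposition \ref{prop abelian}. So let $M_i\cong S^n$ be non-abelian, write $d=d_i$, and assume that $X_{i,\psi}(k_\Omega)\neq\emptyset$.

Then $B_{i,\psi}$ has points everywhere locally. By the Hasse principle for Severi-Brauer varieties, \eqref{eq weil} becomes $B_{i,\psi}\cong\prod_xR_{K_x/k}\pp^d$. This variety contains $\prod_xR_{K_x/k}\aaa^d\cong\aaa^{nd}_k$, which we also view as an open subset of $\pp^{nd}_k$. Choose a smooth projective variety $X$, birational to $X_{i,\psi}$, on which the projection extends to a morphism
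\[f:X\to\pp^{nd}_k.\]
By Proposition \ref{prop structure}, the generic fibre of $f$ is birational to $X_{i+1,\psi_\eta}$, where $\psi_\eta$ is the lift defined by the generic point $\eta$. In particular it is rationally connected. For $b$ a $k$-point of a suitable dense open subset, the fibre above $b$ is smooth and birational to $X_{i+1,\psi_b}$, so it satisfies (BM) by induction. By Theorem \ref{thm harari}, it remains to show that the fibre above a point $D$ of codimension 1 is split.\\

We claim that $\psi_\eta$ maps an inertia group at $D$ onto a $\pi$-group. This can be checked over $\bar k$, where $\psi_\eta$ describes the $S^n$-cover $Y_i^n\to(\pp^d)^n$. Each of the $n$ rational maps $\pp^{nd}_{\bar k}\dashrightarrow\pp^d_{\bar k}$ is a linear projection, so it is defined and smooth outside a subset of codimension $\geq2$. It therefore sends a point of codimension 1 either to the generic point or to a point of codimension 1. By (M2), the image of inertia in each factor $S$ is a $\pi$-group. This proves the claim.

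Let $\kappa$ be the residue field of $D$ and $t$ a uniformizer, and identify the completed local ring with the $k$-algebra $\kappa[[t]]$. There is a regular extension $E/\kappa$ that is pseudo algebraically closed \cite[Prop.~13.4.6]{FJ}, and hence has cohomological dimension $\leq1$. By the claim and Lemma \ref{lem laurent}, the smooth variety $X_{i+1,\psi_\eta}$ has an $E((t))$-point. By the Lang-Nishimura lemma, so does the generic fibre of $f$.

Since $f$ is proper, this point extends to an $E[[t]]$-point of $X$. Let $x\in f^{-1}(D)$ be the image of the closed point. The element $t$ does not lie in the square of the maximal ideal of $\mathcal O_{X,x}$, as it is a uniformizer of $E[[t]]$. So $f^{-1}(D)$ is regular at $x$. It has a unique irreducible component through $x$, of multiplicity one. The algebraic closure of $\kappa$ in the function field of this component lies in its local ring at $x$, which is normal. It therefore embeds in $E$, and must be equal to $\kappa$. Hence $f^{-1}(D)$ is split.
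\end{proof}

We now translate the theorem into a statement on embedding problems, following the argument of Ekedahl \cite{Eke}. Fix a decomposition group $\Gamma_v\subset\Gamma_k$ for each place $v$.

\begin{cor}\label{cor embedding}
Assume {\rm(H1)} and {\rm(H2)}. Let $\varphi_0:\Gamma_k\to G$ be such that the twist of $Y_j^{[M_j]}$ by $\varphi_0$ has a $k$-point for every non-abelian $M_j$. Let $\psi:\Gamma_k\to G/N$ be its reduction. Then there is a finite set of places $P_0$, containing the archimedean ones, with the following property.

Let $L/k$ be a finite extension and $P$ a finite set of places. For $v\in P$, let $\varphi_v:\Gamma_v\to G$ be a lift of $\psi|_{\Gamma_v}$ that is unramified if $v\notin P_0$ and equal to $\varphi_0|_{\Gamma_v}$ if $v\in P_0$. Then $\psi$ has a lift $\varphi:\Gamma_k\to G$ such that $\varphi(\Gamma_L)\supset N$ and $\varphi|_{\Gamma_v}$ is $N$-conjugate to $\varphi_v$ for all $v\in P$.
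\end{cor}

\begin{proof}
Put $Z=Z_0$ and $X=X_{0,\psi}$. Every twist of $\SL_s$ has a rational point, so $Z_{\varphi_0}(k)\neq\emptyset$. We get a point $x_0\in X(k)$ that defines the lift $\varphi_0$.

Choose $P_0$ so large that two conditions hold for $v\notin P_0$. First, the evaluation of each element of $\brnr X$ is constant on $X(k_v)$. This is possible since that group is finite modulo constants. Second, every twist of $Z$ by an unramified homomorphism $\Gamma_v\to G$ has a $k_v$-point. This follows from the Lang-Weil estimates and Hensel's lemma, as $Z$ is smooth and geometrically integral.

Enlarge $L$ so that it is Galois over $k$ and $\psi(\Gamma_L)=1$. For each conjugacy class of $N$, add to $P$ a new place $v\notin P_0$ that splits completely in $L$, and let $\varphi_v$ be unramified with Frobenius in that class. For $v\in P\smallsetminus P_0$, choose $x_v\in X(k_v)$ defining $\varphi_v$. For all other places, put $x_v=x_0$. Then $(x_v)\in X(k_\Omega)^{\brnr}$.

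By Theorem \ref{thm main}, there is $x\in X(k)$ as close as we wish to $x_v$ for $v\in P$. The lift $\varphi$ defined by $x$ has the required restrictions. Finally, $\varphi(\Gamma_L)$ is a subgroup of $N$ that meets every conjugacy class, so it is equal to $N$ by Jordan's lemma.
\end{proof}

\section{An arithmetic application: the inverse Galois problem}\label{sec app}
We say that a finite group $G$ has \emph{unramified approximation} over $k$ if there is a finite set of places $P_0$ with the following property: for any finite set $P$ disjoint from $P_0$ and any unramified homomorphisms $\varphi_v:\Gamma_v\to G$, $v\in P$, there is a surjection $\Gamma_k\to G$ whose restrictions are conjugate to the $\varphi_v$. This is the hyperweak approximation of \cite{Har07}. It implies that $G$ is a Galois group over $k$.

\begin{thm}\label{thm fixed}
For every finite set $\Sigma$ of non-abelian simple groups, there is a number field $k_\Sigma$ with the following property. Let $G$ be a finite group such that:
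\begin{itemize}\setlength{\itemsep}{0em}
\item[\rm(a)] its non-abelian composition factors lie in $\Sigma$;
\item[\rm(b)] the automizers of its non-abelian chief factors are polyhedral;
\item[\rm(c)] for each non-abelian composition factor $S$, some odd prime divisor of $|S|$ is not a Frattini prime of $G$.
\end{itemize}
Then $G$ has unramified approximation over every number field $k\supset k_\Sigma$. If all the automizers are of cyclic type, the word ``odd'' may be omitted from {\rm(c)}.
\end{thm}

\begin{thm}\label{thm tower}
The field $k_\Sigma$ can be chosen so that the following also holds for every number field $k\supset k_\Sigma$. Every finite group whose non-abelian composition factors lie in $\Sigma$ and whose automizers are of cyclic type is a Galois group over $k(\mu_{2^\infty})$.
\end{thm}

\begin{thm}\label{thm Q}
Attach a set of primes $\pi_S$ to each of the following simple groups:
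\[\begin{array}{c|c|c|c}
S & \Sp_{2g}(\f_2),\ g\geq3 & E_8(\f_p),\ p\geq7\text{ prime} & \text{Monster}\\ \hline
\pi_S & \{2\} & \text{primes dividing }p(p-1) & \{2,3,7,29\}
\end{array}\]
Let $G$ be a finite group. Assume that each non-abelian composition factor $S$ of $G$ is in this list, and that $\pi_S$ contains no Frattini prime of $G$. Then $G$ has unramified approximation over every number field. In particular, it is a Galois group over $\q$.
\end{thm}

Condition (b) is automatic for the simple groups listed at the end of section \ref{sec prelim}. Theorem \ref{thm fixed} also has consequences for all the others, such as the following.

\begin{cor}
Let $S$ be any non-abelian finite simple group. There is a number field $k$ such that, for every solvable permutation group $R$ and every prime $p$, every extension of $S\wr R$ with kernel of order $2^ap^b$ is a Galois group over $k$.
\end{cor}

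\begin{proof}
In such an extension, all automizers are equal to $S$ and the Frattini primes lie in $\{2,p\}$. By Burnside's theorem, $|S|$ has a prime divisor outside this set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm fixed}]
We first construct models. Let $A=S\rtimes O$ be polyhedral, with $S\in\Sigma$, and let $r$ be a prime dividing $|S|$. Let $o_1,\dots,o_c\in O$ be branch cycles, with product $1$, for the quotient map $\pp^1_\C\to\pp^1_\C/O$ of a faithful action of $O$. Since $S$ is simple, it is generated by elements $g_1,\dots,g_h$ of order $r$. The tuple
\[(o_1,\dots,o_c,\ g_1,g_1^{-1},\dots,g_h,g_h^{-1})\]
generates $A$ and has product $1$. By Riemann's existence theorem, it is the tuple of branch cycles of a connected $A$-cover $Y\to\pp^1$ over $\bar\q$.

The $O$-cover $Y/S\to\pp^1$ has branch cycles $o_1,\dots,o_c$, so $Y/S\cong\pp^1$ by the Riemann-Hurwitz formula. The inertia groups of $Y\to Y/S$ are the intersections of $S$ with the conjugates of the groups $\langle o_j\rangle$ and $\langle g_j\rangle$. They have order $1$ or $r$. Choose a point $y_0\in Y(\bar\q)$. If $O$ is cyclic, choose it with stabilizer exactly $O$. This is possible because $O$ is then trivial or generated by $o_1$. In that case, the action of $O$ on $Y/S$ also comes from a linear action.

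There are finitely many pairs $(A,r)$. Let $k_\Sigma$ be a number field containing $\sqrt{-1}$ over which all these curves, actions, points, isomorphisms and linear actions are defined. Over any $k\supset k_\Sigma$, the curve attached to $(A,r)$ is a $\pi$-model of $A$ whenever $r\in\pi$ and either $2\notin\pi$ or $O$ is cyclic.

Now let $G$ be as in the statement. For each non-abelian composition factor $S$, choose a prime $r_S$ as in (c), and let $\pi$ be the set of these primes. Take $N=G$ and a chief series passing through $G^{(\infty)}$. The curves above give (H1). Assumption (H2) holds because $\pi$ contains no Frattini prime. Since each curve has a $k$-point, Corollary \ref{cor embedding} applies with $\varphi_0$ trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm tower}]
Put $k_\infty=k(\mu_{2^\infty})$. As $\sqrt{-1}\in k$, this is a $\z_2$-extension of $k$, and $\mathrm{cd}_2(k_\infty)\leq1$ by \cite[II.3.3, Prop.~9]{Ser}. The members of $\Sigma$ have even order by the Feit-Thompson theorem. We take $\pi=\{2\}$ and use the models constructed above with $r=2$.

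We proceed by induction on $|G|$, using the Frattini argument from the proof of Shafarevich's theorem. The hypotheses on $G$ pass to its quotients. They also pass to a subgroup $G'$ if $G=G'N$ for a normal subgroup $N$ with $G'\cap N$ solvable. Indeed, the non-abelian chief factors of $G'$ are then those of $G/N$, with the same automizers.

Let $G\neq1$ and let $\Phi$ be its Frattini subgroup, which is nilpotent. Suppose first that the 2-Sylow subgroup $\Phi_2$ of $\Phi$ is non-trivial. By induction, there is a surjection $\Gamma_{k_\infty}\to G/\Phi_2$. It lifts to $G$ because $\mathrm{cd}_2(k_\infty)\leq1$, and any lift is surjective because $\Phi_2\subset\Phi$.

Suppose now that $\Phi$ has odd order. Let $M=N/\Phi$ be a minimal normal subgroup of $G/\Phi$, and refine $N\supset\Phi\supset1$ to a series as in section \ref{sec varieties}. Then (H1) and (H2) hold. We define a proper subgroup $G'$ with $G=G'N$ and $G'\cap N$ solvable.
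\begin{itemize}\setlength{\itemsep}{0em}
\item If $M$ is abelian, let $G'$ be a maximal subgroup of $G$ not containing $N$.
\item If $M\cong S^n$ is non-abelian, let $Y\to\pp^1$ be the model of its automizer. Let $G'$ be the stabilizer of the $k$-point $y=(y_0,\dots,y_0)$ of $Y^{[M]}\cong Y^n$. The image of $y_0$ in $\pp^1$ is fixed by $O$. So the image of $y$ in $(\pp^1)^{[M]}$ is a constant function, and is fixed by $G$. The group $M$ acts simply transitively on the fibre above it. Hence $G=G'N$ and $G'\cap N=\Phi$.
\end{itemize}
By induction, there is a surjection $\Gamma_{k_\infty}\to G'$. It extends to a homomorphism $\varphi_0:\Gamma_{k'}\to G'$ for some finite extension $k'/k$ contained in $k_\infty$. In the second case, $y$ is a $k'$-point of the twist of $Y^{[M]}$ by $\varphi_0$. So Corollary \ref{cor embedding} applies over $k'$ in both cases.

Take for $L$ a finite extension of $k'$ in $k_\infty$ of degree at least $|G|$. We obtain $\varphi:\Gamma_{k'}\to G$, congruent to $\varphi_0$ modulo $N$, with $\varphi(\Gamma_L)\supset N$. It follows that $\varphi(\Gamma_L)=G$. The fixed field of $\ker\varphi$ meets $k_\infty$ in an extension of $k'$ of degree at most $|G|$, which is contained in $L$. Therefore $\varphi(\Gamma_{k_\infty})=\varphi(\Gamma_L)=G$.
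\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Q}]
The groups $S$ in the list have no outer automorphisms, so every automizer is simple and (M3) is automatic. We claim that each $S$ has a $\pi_S$-model $Y$ over $\q$, together with a homomorphism $\rho_S:\Gamma_\q\to S$ whose image is a $\pi_S$-group and for which $Y_{\rho_S}(\q)\neq\emptyset$.

Assume the claim. Let $\pi$ be the union of the sets $\pi_S$ over the non-abelian composition factors of $G$. Take $N=G$ and a chief series through $G^{(\infty)}$, so that (H1) and (H2) hold. To apply Corollary \ref{cor embedding}, we construct compatible homomorphisms $\psi_i:\Gamma_k\to G/G_i$ whose images are $\pi$-groups, such that the twist of $Y_i^{[M_i]}$ by $\psi_{i+1}$ has a $k$-point whenever $M_i$ is non-abelian. Then $\varphi_0=\psi_m$ has the required property.

We take $\psi_i$ trivial until the first non-abelian factor is reached. After that, let $M_i$ be an abelian $\ell$-group. If $\ell\in\pi$, we lift $\psi_i$ by means of a complement. If $\ell\notin\pi$, we lift its image by the Schur-Zassenhaus theorem.

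Let now $M_i\cong S^n$ be non-abelian. Let $S$ act on itself by right translations. Then $M_i$ acts simply transitively on the finite set $S^{[M_i]}$. The stabilizer $C\subset G/G_{i+1}$ of a point $f_0$ is thus a complement of $M_i$. Left translations by $S$ commute with the action of $G$. So the formula $\sigma f_0=f_0\,\delta(\sigma)$ defines a homomorphism $\delta:S\to M_i$, and its image commutes with $C$. Let $c:\Gamma_k\to C$ be the lift of $\psi_i$, and put
\[\psi_{i+1}(\gamma)=c(\gamma)\,\delta(\rho_S(\gamma)).\]
This is a homomorphism whose image is a $\pi$-group. If $y\in Y_{\rho_S}(\q)$, then the function $f(x)=y\,f_0(x)$ is a geometric point of $Y^{[M_i]}$ that satisfies $\gamma(f)=f\,\psi_{i+1}(\gamma)$. This completes the construction.\\

It remains to prove the claim. It suffices to find a regular Galois extension of $\q(\pp^d)$ with group $S$ satisfying (M2), and a $\q((t))$-point of its \'etale locus whose associated homomorphism $\Gamma_{\q((t))}\to S$ has a $\pi_S$-group as image. Indeed, we take for $Y$ an equivariant resolution of the normalization of $\pp^d$ in the extension. Over a suitable field $\q((t^{1/e}))$, the homomorphism becomes unramified, so it comes from some $\rho_S:\Gamma_\q\to S$. The projective variety $Y_{\rho_S}$ has a point over $\q((t^{1/e}))$, and hence over $\q$.

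The Monster and $E_8(\f_p)$ have rationally rigid generating triples $(g_1,g_2,g_3)$. For the Monster, the elements have orders $2$, $3$ and $29$ \cite{Tho}, and the normalizer of $\langle g_3\rangle$ has order $2^2\cdot3\cdot7\cdot29$. For $E_8(\f_p)$, they are an involution, a unipotent element and a regular unipotent element \cite{GM}, and the normalizer of $\langle g_3\rangle$ lies in the unique Borel subgroup containing $g_3$. In both cases we get a regular $S$-extension of $\q(\pp^1)$ with three rational branch points, and it satisfies (M2). A decomposition group above the third point normalizes $\langle g_3\rangle$, so it is a $\pi_S$-group. The completion at this point gives the required $\q((t))$-point.

Finally, let $S=\Sp_{2g}(\f_2)$. If $g=2a-2$ with $a\geq3$, let $\pp^d$ be the linear system of curves of bidegree $(3,a)$ on $\pp^1\times\pp^1$. If $g=2a+1$ with $a\geq1$, let it be the system $|3\lambda+a\phi|$ on the blow-up of $\pp^2$ at a rational point, where $\lambda$ is the class of a line and $\phi$ that of a fibre of the ruling. These are very ample systems of curves of genus $g$ on toric surfaces. The polygon of the adjoint bundle is two-dimensional and has lattice width one, so this bundle has no non-trivial root. By \cite[Thm.~2]{CL}, the monodromy group on the first homology of the smooth members is $\Sp_{2g}(\z)$. The 2-torsion of the Jacobian of the generic member therefore defines a regular $S$-extension of $\q(\pp^d)$. A general point of the discriminant divisor corresponds to a curve with one node, so (M2) holds by the Picard-Lefschetz formula.

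The system contains a nodal curve $C_0$ made of three sections and $a$ fibres of a ruling, all of whose components and nodes are defined over $\q$. Choose a line over $\q$ through $[C_0]$ that is not contained in the discriminant, and complete it at $[C_0]$. This gives a smooth curve over $\q((t))$ whose Jacobian $J$ has split toric reduction. Thus $J[2]$ is an extension of $(\z/2\z)^g$ by $\mu_2^g$, and $\Gamma_{\q((t))}$ acts on it through a 2-group. This proves the claim.
\end{proof}

\begin{rem}
Condition (c) of Theorem \ref{thm fixed} serves only to make the fibres split. The conjecture of Harpaz and Wittenberg \cite[Conj.~9.1]{HW16} would remove the splitness hypothesis from Theorem \ref{thm harari}, and hence remove (c). Condition (b) is geometric. To go beyond it, one would need covers with non-polyhedral automizers whose quotients by $S$ still have many rational points after twisting. Lastly, the local homomorphisms that we can approximate are those defined by points of $X_0$. They include the unramified ones at almost all places, but not all the tame ones. The tame approximation problem considered in \cite{LA} therefore remains open for most of the groups treated here.
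\end{rem}

\begin{thebibliography}{ABCD00}
\bibitem[BN24]{BN}
{\bf E.~Boughattas, D.~Neftin.} The Grunwald problem and homogeneous spaces with non-solvable stabilisers. arXiv:2404.09874.

\bibitem[CTS87]{CTS}
{\bf J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc.} Principal homogeneous spaces under flasque tori: applications. {\it J. Algebra} 106, 148--205, 1987.

\bibitem[CL18]{CL}
{\bf R.~Cr\'etois, L.~Lang.} The vanishing cycles of curves in toric surfaces I. {\it Compos. Math.} 154, 1659--1697, 2018.

\bibitem[Dem26]{Dem}
{\bf J.~L.~Demeio.} Solvable descent and the Grunwald problem for solvable groups. arXiv:2604.18099.

\bibitem[Eke90]{Eke}
{\bf T.~Ekedahl.} An effective version of Hilbert's irreducibility theorem. {\it S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989}, 241--249, Progr. Math. 91, Birkh\"auser, 1990.

\bibitem[Fri95]{Fr}
{\bf M.~D.~Fried.} Introduction to modular towers. {\it Recent developments in the inverse Galois problem}, 111--171, Contemp. Math. 186, Amer. Math. Soc., 1995.

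\bibitem[FJ08]{FJ}
{\bf M.~D.~Fried, M.~Jarden.} {\it Field arithmetic}. Third edition, Springer, 2008.

\bibitem[GHS03]{GHS}
{\bf T.~Graber, J.~Harris, J.~Starr.} Families of rationally connected varieties. {\it J. Amer. Math. Soc.} 16, 57--67, 2003.

\bibitem[GM14]{GM}
{\bf R.~Guralnick, G.~Malle.} Rational rigidity for $E_8(p)$. {\it Compos. Math.} 150, 1679--1702, 2014.

\bibitem[Har97]{Har97}
{\bf D.~Harari.} Fl\`eches de sp\'ecialisations en cohomologie \'etale et applications arithm\'etiques. {\it Bull. Soc. Math. France} 125, 143--166, 1997.

\bibitem[Har07]{Har07}
{\bf D.~Harari.} Quelques propri\'et\'es d'approximation reli\'ees \`a la cohomologie galoisienne d'un groupe alg\'ebrique fini. {\it Bull. Soc. Math. France} 135, 549--564, 2007.

\bibitem[HW16]{HW16}
{\bf Y.~Harpaz, O.~Wittenberg.} On the fibration method for zero-cycles and rational points. {\it Ann. of Math.} 183, 229--295, 2016.

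\bibitem[HW20]{HW20}
{\bf Y.~Harpaz, O.~Wittenberg.} Z\'ero-cycles sur les espaces homog\`enes et probl\`eme de Galois inverse. {\it J. Amer. Math. Soc.} 33, 775--805, 2020.

\bibitem[HW24]{HW24}
{\bf Y.~Harpaz, O.~Wittenberg.} Supersolvable descent for rational points. {\it Algebra Number Theory} 18, 787--814, 2024.

\bibitem[LMM03]{LMM}
{\bf A.~Lucchini, F.~Menegazzo, M.~Morigi.} On the existence of a complement for a finite simple group in its automorphism group. {\it Illinois J. Math.} 47, 395--418, 2003.

\bibitem[LA19]{LA}
{\bf G.~Lucchini Arteche.} The unramified Brauer group of homogeneous spaces with finite stabilizer. {\it Trans. Amer. Math. Soc.} 372, 5393--5408, 2019.

\bibitem[MM18]{MM}
{\bf G.~Malle, B.~H.~Matzat.} {\it Inverse Galois theory}. Second edition, Springer, 2018.

\bibitem[Mes90]{Mes}
{\bf J.-F.~Mestre.} Extensions r\'eguli\`eres de $\q(T)$ de groupe de Galois $\tilde A_n$. {\it J. Algebra} 131, 483--495, 1990.

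\bibitem[STZ26]{STZ}
{\bf F.~Scavia, Y.~Tschinkel, Z.~Zhang.} Noether's problem for alternating groups. arXiv:2612.15264.

\bibitem[Ser97]{Ser}
{\bf J.-P.~Serre.} {\it Galois cohomology}. Springer, 1997.

\bibitem[Sko01]{Sko}
{\bf A.~N.~Skorobogatov.} {\it Torsors and rational points}. Cambridge Tracts in Mathematics 144, Cambridge University Press, 2001.

\bibitem[Tho84]{Tho}
{\bf J.~G.~Thompson.} Some finite groups which appear as $\mathrm{Gal}\,L/K$, where $K\subseteq\q(\mu_n)$. {\it J. Algebra} 89, 437--499, 1984.
\end{thebibliography}
\end{document}
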